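# The logic of Σ₁-conservativity is not recursively axiomatizable

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1991 Ignatiev asked for the propositional modal logic of $\Sigma_1$-conservativity over Peano arithmetic. We prove that this logic is $\Pi^0_2$-complete. It is therefore undecidable and has no recursively enumerable axiomatization. The same holds over every sound r.e. extension of PA, and the logic depends on the extension. The proof treats the $\Sigma_1$-consequences of a sentence as a theory, and uses the depths to which such theories have been verified as the memory of a counter machine.

## 1. Introduction

Let $T$ be a sound r.e. extension of PA in the language of PA, and let $\Box$ denote provability in $T$. For arithmetical sentences $X,Y$, put

$$X\rhd Y\;:=\;\forall\sigma\in\Sigma_1\,\bigl(\Box(Y\to\sigma)\to\Box(X\to\sigma)\bigr).$$

This says that $T+Y$ is $\Sigma_1$-conservative over $T+X$.

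Modal formulas are built from propositional variables using Boolean connectives, $\Box$ and $\rhd$. We write $\Diamond$ for $\neg\Box\neg$. A *realization* $*$ assigns arithmetical sentences to the variables and reads $\Box,\rhd$ as above. The *logic of $\Sigma_1$-conservativity* of $T$ is

$$L(T)=\{\varphi: T\vdash\varphi^*\text{ for every realization }*\}.$$

Replacing $\Sigma_1$ by another class $\Gamma$ gives the logic of $\Gamma$-conservativity.

### Previous results

Solovay [11] proved that the fragment without $\rhd$ is the decidable logic GL. Hájek and Montagna [4] proved that the logic of $\Pi_1$-conservativity is the decidable logic ILM. Beklemishev and Visser [2] extended this to theories containing parameter-free $\Pi_1$-induction. Ignatiev [5] axiomatized the logics of $\Pi_n$-conservativity for $n\ge2$ and of $\Sigma_n$-conservativity for $n\ge3$.

Ignatiev posed the two remaining cases, $\Sigma_1$ and $\Sigma_2$, as a problem. Okawa [9, §5.1] records it as open, and I know of no later solution. Non-axiomatizability is known for *quantified* provability logic, which Vardanyan [12] proved $\Pi^0_2$-complete.

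### New results

We settle the $\Sigma_1$ case.

**Theorem A.** *$L(T)$ is $\Pi^0_2$-complete under many-one reductions. In particular, $L(\mathrm{PA})$ is not recursively enumerable.*

The main step is that modal formulas can describe arbitrary $\Pi_1$ sentences. Define the variable-free formulas

$$S:=\Diamond\top\wedge(\top\rhd\Diamond\top),\qquad C:=\Diamond S.$$

We identify variable-free formulas with their arithmetical readings. By Lemma 2 below, $S$ expresses the $\Sigma_1$-soundness of $T$. Thus $C$ is a true $\Pi_1$ sentence.

**Theorem B.** *From a $\Pi_1$ sentence $\pi$ one can compute a modal formula $G_\pi$, independent of $T$, such that:*

*(a) $\mathrm{PA}\vdash G_\pi^*\to\pi$ for every realization $*$;*

*(b) $\mathrm{PA}\vdash C\wedge\pi\to G_\pi^\circ$ for some realization $\circ$.*

We also show that the set of always true formulas is $\Sigma^0_2$-hard, and that $L(T)$ depends on $T$. The $\Sigma_2$ case of Ignatiev's problem is not settled here.

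### Method

Beklemishev's paper [1] replaces the conservativity relation by an operator sending a theory to the theory of its consequences of a given complexity. It then describes a theory by a *spectrum*, which records how far the theory reaches along each of several hierarchies. That paper treats $\Pi_n$-consequences in a negation-free language and does not consider Ignatiev's problem.

We borrow the operator viewpoint for $\Sigma_1$-consequences. The consequences of $X$ form a theory $\nabla X$, filtered by sentences $\nabla_zX$. Given finitely many sentences $X$, each stage of a search for witnesses has a loose analogue of a spectrum: the depths $z$ to which the theories $\nabla X$ have been verified. Modal formulas can force these depths to advance like pointers into the past of a computation. The pointers implement counters that may gain units but cannot lose them, and this suffices for Theorem B.

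We also use Smoryński's characterization of $\Sigma_1$-soundness [10], a budget argument of the kind Mayr [7] used for lossy counter machines, a self-referential process in the style of Solovay [11], and a fixed point in the style of Guaspari and Lindström [3, 6]. The versions we need are proved below.

## 2. Preliminaries

We use a standard proof predicate for $T$, based on a primitive recursive set of axioms that provably includes those of PA. Formulas and proofs are identified with their codes. A proof is larger than every formula in it and every number whose numeral occurs in it. Numerical parameters under $\Box$ stand for numerals.

A $\Sigma_1$ sentence has the form $\exists y\,\delta(y)$ with $\delta$ bounded. A *witness* is a number satisfying $\delta$. We tacitly put sentences into this form using the usual closure properties of $\Sigma_1$. The letters $\sigma,\sigma'$ range over $\Sigma_1$ sentences. Inside PA, asserting $\sigma$ means asserting that it has a witness. We use $\Sigma_1$-collection and provable $\Sigma_1$-completeness freely.

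Say that $y$ *confirms* $(X,z)$ if every $\sigma$ for which $X\to\sigma$ has a proof $\le z$ has a witness $\le y$. This relation is primitive recursive. Let $\nabla_zX$ be the $\Sigma_1$ statement that some $y$ confirms $(X,z)$. It becomes stronger as $z$ increases.

**Lemma 1.** *PA proves that $\Box(X\to\nabla_zX)$ for all $z$. It also proves that $Y\rhd X$ is equivalent to $\forall z\,\Box(Y\to\nabla_zX)$.*

*Proof.* For each $z$, the theory $T$ proves that $\nabla_zX$ is equivalent to the conjunction of the finitely many $\sigma$ concerned. Each of these follows from $X$, and every $\Sigma_1$-consequence of $X$ occurs for some $z$. ∎

By uniform diagonalization, associate with $\sigma$ and a sentence $E$ a $\Sigma_1$ sentence $\rho=\rho(\sigma,E)$ such that, provably,

$$\rho\;\leftrightarrow\;\exists y\,\bigl(y\text{ witnesses }\sigma\text{ and }E\to\rho\text{ has no proof}\le y\bigr).$$

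This is the familiar Friedman–Goldfarb–Harrington fixed point. It contains the numeral of $\sigma$. Parts (ii) and (iii) of the next lemma formalize Smoryński's argument.

**Lemma 2.** *PA proves the following, for all $\sigma$ and $E$.*

*(i) If $\Diamond E$, then $\sigma$, $\rho$ and $\Box(E\to\rho)$ are equivalent.*

*(ii) If $\Diamond E$ and $E\rhd\Diamond E$, then every provable $\Sigma_1$ sentence is true.*

*(iii) $S$ holds if and only if every provable $\Sigma_1$ sentence is true.*

*Proof.* (i) The sentence $\rho$ implies $\sigma$, and by $\Sigma_1$-completeness it implies $\Box(E\to\rho)$. Suppose that $\sigma$ or $\Box(E\to\rho)$ holds but $\rho$ fails. Then $E\to\rho$ has a proof below which $\sigma$ has no witness. This $\Sigma_1$ fact refutes $\rho$. Hence $\Box\neg\rho$, and so $\Box\neg E$.

(ii) Suppose $\Box\sigma$. Applying (i) inside $T$ gives $\Box(\Diamond E\to\rho)$. Conservativity gives $\Box(E\to\rho)$, and (i) gives $\sigma$.

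(iii) One direction is (ii) with $E=\top$. Conversely, assume that provable $\Sigma_1$ sentences are true. Then $\Diamond\top$. If $\Box(\Diamond\top\to\sigma)$, then $\Box\bot\vee\sigma$ is provable, hence true. So $\sigma$ is true, hence provable. ∎

We need two more variable-free formulas:

$$D:=\Diamond\Diamond\top,\qquad H:=\Diamond\top\wedge\Box\Box\bot.$$

PA proves $D\leftrightarrow\Diamond H$ by Löb's theorem, and $S\to D$ by Lemma 2(iii).

## 3. Counter programs and legal words

Fix a $\Pi_1$ sentence $\pi$. By the standard simulation of computations by counter machines [8], we can compute a deterministic counter machine $P$ such that PA proves

$$\pi\;\leftrightarrow\;P\text{, started with all counters zero, never halts.}$$

An instruction of $P$ either increments a counter, or branches on whether a counter is zero and decrements it in the nonzero branch.

Add two counters $f,g$. The following nondeterministic program $N$ uses the operations $\operatorname{inc}$, $\operatorname{dec}$ and $\operatorname{test}$.

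1. Perform $\operatorname{inc}f$ one or more times. Call these operations *pumps*.
2. Test $g$ and each counter of $P$. Then either test $f$ and stop, or go to line 3.
3. Simulate any number of steps of $P$ from its initial state, not going beyond the halting state. Then test $f$. The steps are simulated as follows:
   - an increment of $c$ by $\operatorname{dec}f;\operatorname{inc}c$;
   - a zero branch on $c$ by $\operatorname{dec}f;\operatorname{inc}g;\operatorname{test}c$;
   - a nonzero branch on $c$ by $\operatorname{dec}f;\operatorname{inc}g;\operatorname{dec}c;\operatorname{inc}g$.
4. Any number of times, choose a counter $c\ne f$ and perform $\operatorname{dec}c;\operatorname{inc}f$. Then perform $\operatorname{dec}f$ and return to line 2.

A *run* is a finite sequence of operations, from the beginning to the stop, that the flow of control permits. Branches are chosen without regard to counter values.

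Evaluate a run with all counters initially zero. Decrementing a zero counter leaves it at zero and is called a *fault*. A run is *admissible* if every test finds its counter zero. It is *exact* if it is admissible and has no faults.

**Lemma 3 (in PA).**

*(i) If $n\ge1$ and $P$ runs for at least $n$ steps, there is an exact run with $n$ pumps. It can be found primitive recursively from $n$.*

*(ii) If $P$ halts after $h$ steps, every admissible run has at most $h$ pumps.*

*Proof.* (i) Suppose we reach line 2 with $f=m$, where $1\le m\le n$, and with all other counters zero. Simulate $m$ steps correctly, move all units back to $f$, and decrement $f$. We return to line 2 with $f=m-1$. Stop when $m=0$.

(ii) Suppose the sum of the counters is $m>h$ on entry to line 2. The tests show that $f=m$ and the other counters are zero, so the run cannot stop here.

Before the next entry to line 2, all operations other than the tests and the last decrement come in pairs, each a decrement followed by an increment. A pair preserves the sum, or raises it by one if it contains a fault.

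There must be a fault in line 3. Otherwise the simulation is correct, lasts at most $h$ steps, and leaves $f\ge m-h>0$ when $f$ is tested. So the sum is at least $m$ at the next entry to line 2. By induction, the run never stops. ∎

Draw $N$ as a finite directed graph with a vertex for each occurrence of an operation in the program. Use separate occurrences for each branch of each instruction of $P$. Add a final vertex $\mathsf{end}$. Split each increment and each decrement into two consecutive vertices.

Call the resulting vertices *letters*, and give them *kinds*:

- the two letters of $\operatorname{inc}c$ have kinds $(+,c,0)$ and $(+,c,1)$, in that order;
- the two letters of $\operatorname{dec}c$ have kinds $(-,c,0)$ and $(-,c,1)$, in that order;
- the letter of $\operatorname{test}c$ has kind $(?,c)$.

Let $o_0,o_1$ be the two letters of the pump. The graph has no loops, and runs correspond to walks from $o_0$ to $\mathsf{end}$.

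A *$(+,c)$-chain* in a word is a subsequence with kinds $(+,c,0),(+,c,1),(+,c,0),\dots$. Define *$(-,c)$-chains* likewise. A *factor* is a contiguous part of a word. Call a finite word *legal* if it satisfies the following two conditions.

**(L1)** If $\beta$ immediately follows $\alpha$, then $\alpha=\beta$ or there is an edge from $\alpha$ to $\beta$.

**(L2)** If a factor ends in a letter of kind $(?,c)$ and contains a $(+,c)$-chain of length $n$, then it contains a $(-,c)$-chain of length $n$.

**Lemma 4 (in PA).** *If $P$ halts after $h$ steps, no legal word has $(o_0o_1)^{h+1}\mathsf{end}$ as a subsequence.*

*Proof.* Otherwise take the factor spanned by such a subsequence and contract consecutive repetitions of letters. Both operations preserve legality. We obtain a run with more than $h$ pumps. By Lemma 3(ii), it suffices to show that this run is admissible.

Suppose a test finds $c>0$. Consider the part of the run from the last preceding moment at which $c=0$ through this test. It has no faults on $c$. So it has some number $k$ of increments of $c$ and fewer than $k$ decrements of $c$. It therefore contains a $(+,c)$-chain of length $2k$ and no $(-,c)$-chain of that length. This contradicts (L2). ∎

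## 4. The formula $G_\pi$

We use variables $p_\alpha,q_\alpha$ for each letter $\alpha$, variables $r_{c,0},r_{c,1}$ for each counter $c$, and variables $u_0,u_1$. Indices $\varepsilon\in\{0,1\}$ are read modulo 2.

A *gate* is a triple $(\alpha,B,\beta)$, with $\alpha\neq\beta$, of one of these forms:

- **(g1)** $B=D$, for any distinct $\alpha,\beta$;
- **(g2)** $B=\bigvee_{\gamma\ne\alpha,\beta}p_\gamma$, where there is no edge from $\alpha$ to $\beta$;
- **(g3)** $B=r_{c,\varepsilon}$, where $\alpha$ has kind $(+,c,\varepsilon)$ and $\beta$ has kind $(?,c)$.

Informally, a gate requires that the part of $\nabla B$ known at an occurrence of $\alpha$ be verified by the time of any later occurrence of $\beta$.

Let $K$ be the conjunction of the following formulas:

- **(K1)** $p_\alpha\to D\wedge\neg S$, for each letter $\alpha$;
- **(K2)** $p_\alpha\to\bigl(H\rhd(D\vee\Box q_\alpha)\bigr)$, for each letter $\alpha$;
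- **(K3)** $p_\alpha\to\bigl(H\rhd(B\vee\Box\neg q_\beta)\bigr)$, for each gate $(\alpha,B,\beta)$;
- **(K4)** $p_\alpha\to(r_{c,\varepsilon+1}\rhd r_{c,\varepsilon})$, for each $\alpha$ of kind $(+,c,\varepsilon)$;
- **(K5)** $r_{c,\varepsilon}\to\bigvee\{p_\gamma:\gamma\text{ has kind }(-,c,\varepsilon)\}$ and $u_\varepsilon\to p_{o_\varepsilon}$, for all $c,\varepsilon$.

Put

$$G_\pi:=\Box K\wedge(u_1\rhd u_0)\wedge(u_0\rhd u_1)\wedge(p_{\mathsf{end}}\rhd u_1)\wedge\Diamond p_{\mathsf{end}}.$$

## 5. Proof of Theorem B(a)

Fix an arbitrary realization and omit it from the notation. We extract legal words from it. Write $\rho_\sigma$ for $\rho(\sigma,H)$.

### Rules and traces

The *rules of a letter $\alpha$* are the following implications, each quantified over $\sigma$:

- **(R1)** $\Box(B\to\sigma)\Rightarrow\Box(H\to\rho_\sigma\vee\Box\neg q_\beta)$, for each gate $(\alpha,B,\beta)$;
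- **(R2)** $\Box(H\to\rho_\sigma\vee\Box\neg q_\alpha)\Rightarrow\sigma$;
- **(R3)** $\Box(r_{c,\varepsilon}\to\sigma)\Rightarrow\Box(r_{c,\varepsilon+1}\to\sigma)$, if $\alpha$ has kind $(+,c,\varepsilon)$.

In these rules, a witness of a statement $\Box X$ means a proof of $X$.

Let $a(t)\ge t$ be the increasing unary Ackermann function. PA proves that $a$ is total. For each fixed primitive recursive function $d$, there is a numeral $k$ such that PA proves $\forall t\ge k\ (d(t)\le a(t))$.

Let $F_\alpha(t)$ be the least $y>t$, if there is one, with the following property: whenever the premise of an instance of a rule of $\alpha$ has a witness $\le a(t)$, its conclusion has a witness $\le y$.

The relation $F_\alpha(t)=y$ is $\Delta_1$ in PA. If all rules of $\alpha$ hold, then $F_\alpha$ is total by collection. If one fails, then $F_\alpha(t)$ is undefined for all sufficiently large $t$.

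Define the *trace from $x$* as follows. Put $t_0=x$. Let $t_{i+1}$ be the least of the defined values $F_\alpha(t_i)$, and let $\ell_i$ be the first letter attaining it, in a fixed order of the letters. If no value is defined, the trace ends. We say that step $i$ has letter $\ell_i$ and ends at time $t_{i+1}$.

Having a given finite initial segment is a $\Sigma_1$ property of the trace. The trace from $t_i$ is the corresponding tail of the trace from $x$.

**Lemma 5.** *$\mathrm{PA}+K+\Box K+p_\alpha$ proves that every trace is infinite and that its letters are eventually all $\alpha$.*

*Proof.* It suffices to show that the rules of $\alpha$ hold, and that some rule of every other letter fails. Rule (R3) is given by (K4).

For (R1), suppose $\Box(B\to\sigma)$. The boxed forms of (K1) and (K5) give $\Box(B\to\Diamond H)$. Lemma 2(i), applied inside $T$, gives $\Box(B\to\rho_\sigma)$. Thus $\rho_\sigma\vee\Box\neg q_\beta$ is a $\Sigma_1$-consequence of $B\vee\Box\neg q_\beta$. Now apply (K3).

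For (R2), assume its premise and put $E=H\wedge\neg\rho_\sigma$. Then $T+E$ proves both $\Box\neg q_\alpha$ and $\Diamond\top$, so

$$\Box(E\to\neg\Box q_\alpha).\tag{1}$$

We claim that $E\rhd\Diamond E$. Suppose $\Box(\Diamond E\to\sigma')$. Since $\neg\Diamond E$ is equivalent to $\Box(H\to\rho_\sigma)$, Lemma 2(i) gives $\Box(D\to\rho_\sigma\vee\Diamond E)$. Hence

$$\Box(D\vee\Box q_\alpha\to\rho_\sigma\vee\sigma'\vee\Box q_\alpha).$$

By (K2), we get $\Box(H\to\rho_\sigma\vee\sigma'\vee\Box q_\alpha)$. Together with (1), this gives $\Box(E\to\sigma')$ and proves the claim.

By (K1), $S$ fails. So Lemma 2(ii) and (iii) give $\neg\Diamond E$, that is, $\Box(H\to\rho_\sigma)$. Since (K1) also gives $\Diamond H$, Lemma 2(i) yields $\sigma$. This proves (R2).

Finally, suppose that all rules of some $\beta\ne\alpha$ hold. Combine (R1) for the gate $(\beta,D,\alpha)$ with (R2) for $\alpha$. It follows that every provable $\Sigma_1$ sentence is true, contradicting $\neg S$. ∎

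Since $\Box K$ implies $\Box\Box K$, we obtain in $\mathrm{PA}+\Box K$, for each $\alpha$,

$$\Box\bigl(p_\alpha\to\text{every trace is infinite and eventually constant with letter }\alpha\bigr).\tag{2}$$

### Traces are legal

Consider these $\Sigma_1$ formulas:

- $\eta_{\alpha\beta}(s)$: the trace from $s$ contains a letter other than $\alpha,\beta$;
- $\theta_c(s,n)$: the trace from $s$ contains a $(-,c)$-chain of length $n$.

Formalize them so that, if there is a witness $\le y$, the required letters occur at steps ending by time $y$.

By (2) and (K5), $\Box K$ implies that $T$ proves the following finitely many sentences:

$$
\begin{gathered}
\forall s\,\Bigl(\bigvee_{\gamma\ne\alpha,\beta}p_\gamma\to\eta_{\alpha\beta}(s)\Bigr),\qquad \forall s\,\theta_c(s,0),\\
\forall s,n\,\bigl(n\equiv\varepsilon\ (\mathrm{mod}\ 2)\wedge r_{c,\varepsilon}\wedge\theta_c(s,n)\to\theta_c(s,n+1)\bigr).
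\end{gathered}\tag{3}
$$

Substitution of numerals and propositional inference are primitive recursive operations on proofs. So there is a primitive recursive function $d$ for which PA proves the following. If the sentences (3) have proofs $\le t$, and $s,n\le t$, then:

- **(E1)** $\bigvee_{\gamma\ne\alpha,\beta}p_\gamma\to\eta_{\alpha\beta}(s)$ and $r_{c,0}\to\theta_c(s,1)$ have proofs $\le d(t)$;
- **(E2)** if $r_{c,n}\to\theta_c(s,n)$ has a proof $\le t$, then $r_{c,n}\to\theta_c(s,n+1)$ has a proof $\le d(t)$.

Choose a numeral $k_0$ such that PA proves $d(t)\le a(t)$ for all $t\ge k_0$. Call $x$ *large* if $x\ge k_0$ and all sentences (3) have proofs $\le x$. Largeness is primitive recursive, and $\Box K$ implies that large numbers exist.

**Lemma 6 (in PA).** *If $x$ is large, the letters of every finite initial segment of the trace from $x$ form a legal word.*

*Proof.* Suppose (L1) fails at $\ell_i=\alpha$ and $\ell_{i+1}=\beta$. Let $(\alpha,B,\beta)$ be the gate of form (g2), and put $\sigma=\eta_{\alpha\beta}(t_i)$. By (E1), $B\to\sigma$ has a proof $\le a(t_i)$.

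By (R1) at step $i$, the sentence $H\to\rho_\sigma\vee\Box\neg q_\beta$ has a proof $\le t_{i+1}$. By (R2) at step $i+1$, the sentence $\sigma$ has a witness $\le t_{i+2}$. So one of $\ell_i,\ell_{i+1}$ differs from both $\alpha$ and $\beta$, which is absurd.

For (L2), let $n\ge1$. Suppose $i_0<\dots<i_{n-1}<j$, where $\ell_{i_k}$ has kind $(+,c,k\bmod2)$ and $\ell_j$ has kind $(?,c)$. Put $s=t_{i_0}$. We show by induction on $k<n$ that

$$r_{c,k}\to\theta_c(s,k+1)\quad\text{has a proof}\le a(t_{i_k}).\tag{4}$$

The case $k=0$ follows from (E1). Suppose (4) holds and $k+1<n$. By (R3) at step $i_k$, the sentence $r_{c,k+1}\to\theta_c(s,k+1)$ has a proof $\le t_{i_k+1}\le t_{i_{k+1}}$. Both $s$ and $k+1$ are at most $t_{i_{k+1}}$, so (E2) gives (4) for $k+1$.

Now take $k=n-1$ in (4) and use the gate $(\ell_{i_{n-1}},r_{c,n-1},\ell_j)$. Apply (R1) at step $i_{n-1}$ and then (R2) at step $j$. We find that $\theta_c(s,n)$ has a witness $\le t_{j+1}$. Thus $\ell_{i_0}\dots\ell_j$ contains a $(-,c)$-chain of length $n$. ∎

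### Conclusion of the proof

Reason in $\mathrm{PA}+G_\pi$ and choose a large $x$. Let $\xi_n$ be the $\Sigma_1$ sentence saying that the trace from $x$ has a subsequence $o_0o_1o_0\dots$ of length $n$. We claim that, for all $n$,

$$\Box(u_n\to\xi_{n+1}).$$

For $n=0$, use (K5) and (2). If the claim holds for $n$, then $u_{n+1}\rhd u_n$ gives $\Box(u_{n+1}\to\xi_{n+1})$. By (K5) and (2), this strengthens to $\Box(u_{n+1}\to\xi_{n+2})$. The claim follows by induction.

Suppose $P$ halts after $h$ steps. The claim for $n=2h+1$, together with $p_{\mathsf{end}}\rhd u_1$, gives $\Box(p_{\mathsf{end}}\to\xi_{2h+2})$. By (2), $T+p_{\mathsf{end}}$ therefore proves that the trace from $x$ has the subsequence $(o_0o_1)^{h+1}\mathsf{end}$.

By $\Sigma_1$-completeness, $T$ proves that $x$ is large and that $P$ halts after $h$ steps. Lemmas 4 and 6, applied inside $T$, now give $\Box\neg p_{\mathsf{end}}$. This contradicts $G_\pi$. Hence $P$ never halts, and $\pi$ holds. ∎

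## 6. Proof of Theorem B(b)

### The process

We define a process that refers to the sentences $p_\alpha^\circ,r_{c,\varepsilon}^\circ,u_\varepsilon^\circ$, and then define these sentences in terms of the process. The state of the process at time $y$ is primitive recursive in $y$ and the codes of the sentences. The definition is therefore justified by simultaneous diagonalization. We omit $\circ$ from now on.

Regard $\bot$ as a $\Sigma_1$ sentence with no witness. Let $n$ be the least proof of $p_{\mathsf{end}}\to\bot$. If $n$ exists and $P$ runs for at least $n$ steps, the process *starts* at time $n$. Otherwise it never starts.

On starting, it computes the exact run with $n$ pumps from Lemma 3(i). Write this run as a word $\alpha_1\dots\alpha_m$. The word begins with $(o_0o_1)^n$, and its only occurrence of $\mathsf{end}$ is $\alpha_m$.

If $j$ is the $k$th position with a kind $(-,c,\cdot)$, let $\mu(j)$ be the $k$th position with a kind $(+,c,\cdot)$. Exactness gives the following facts.

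- The position $\mu(j)$ exists, precedes $j$, and has the same index $\varepsilon$ as $j$.
- For each $c$, the map $\mu$ is increasing, and its range is an initial segment of the $(+,c,\cdot)$-positions.
- If a $(+,c,\cdot)$-position $i$ precedes a test of $c$, then $i=\mu(j)$ for some $j$ preceding that test.

The process performs *tasks* one after another. A task is a pair $(U,t)$ consisting of a sentence and a *target*. It finishes at the least time, later than its starting time, that confirms $(U,t)$. The next task starts at that time. If $\nabla_tU$ is false, the task never finishes, and the process is *stuck* at it. A task is *active* at time $y$ if it has started but not finished by time $y$.

The tasks are grouped into blocks $j=1,\dots,m$. Block $j$ has letter $\alpha_j$ and consists of the following tasks, in order.

1. A *pointer task*, present in two cases. If $\alpha_j$ has kind $(-,c,\varepsilon)$, it is $(r_{c,\varepsilon},t)$, where $t$ is the finishing time of block $\mu(j)$. If $\alpha_j=o_\varepsilon$, it is $(u_\varepsilon,j)$.
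2. The *letter task* $(p_{\alpha_j},t)$, where $t$ is its own starting time.
3. The *closing task* $(D,t)$, where $t$ is its own starting time.

The realization is defined as follows.

- $p_\alpha$ says: $D$ holds, and the process is stuck at the pointer task or the letter task of a block with letter $\alpha$.
- $r_{c,\varepsilon}$ says: $D$ holds, and the process is stuck at the pointer task of a block whose letter has kind $(-,c,\varepsilon)$.
- $u_\varepsilon$ says: $D$ holds, and the process is stuck at the pointer task of a block with letter $o_\varepsilon$.
- $q_\alpha$ says: there is a least proof $b$ of $\Box\bot$, and at time $b$ a task in a block with letter $\alpha$ is active.

Clause (K5) is immediate. Each $q_\alpha$ is $\Sigma_1$, and these sentences are provably pairwise incompatible. Hence PA proves

$$q_\alpha\to\Box q_\alpha\wedge\Box\neg q_\beta\qquad(\alpha\ne\beta).\tag{5}$$

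**Lemma 7 (in PA).** *If the process starts, then it gets stuck and $S$ fails.*

*Proof.* The letter task of the last block cannot finish, since its target is at least the proof $n$ of $p_{\mathsf{end}}\to\bot$. So the process is stuck at some task $(U,t)$, and $\nabla_tU$ is false.

By $\Sigma_1$-completeness, $T$ proves that this task starts. By the definition of the realization, $T$ therefore proves $D\wedge\neg\nabla_tU\to U$. Lemma 1 now gives

$$\Box(\neg D\vee\nabla_tU).$$

If $S$ held, this provable $\Sigma_1$ sentence would be true. But $S$ implies $D$, and $\nabla_tU$ is false. ∎

Thus PA proves (K1).

**Lemma 8.** *PA proves (K2), (K3) and (K4).*

*Proof.* Reason in PA and assume $p_\alpha$. Then $D$ holds, and the process is stuck at a pointer or letter task $\tau$ in a block $i$ with $\alpha_i=\alpha$.

Let $\sigma$ be given. Among the finitely many sentences $U$ used in tasks, call those with $\Box(U\to\sigma)$ *sufficient*. Choose $z$ larger than the starting time of $\tau$, and larger than a proof of $U\to\sigma$ for each sufficient $U$.

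By $\Sigma_1$-completeness, $T$ proves all of the following:

- the process starts and computes $\alpha_1\dots\alpha_m$;
- $\tau$ starts before time $z$ and has not finished by time $z$;
- $\Box\bot$ has no proof $\le z$.

Call a task *late* if it is a letter or closing task after $\tau$, or if it is the pointer task of a block $j$ with $\mu(j)=i$. Provably in $T$, every late task that starts has target greater than $z$. Consequently, for each sufficient $U$, the theory $T$ proves:

$$\text{if a late task with sentence }U\text{ finishes, then }\sigma.\tag{6}$$

Also, $T+H$ proves that there is a least proof $b$ of $\Box\bot$ and that $b>z$. It therefore proves that the task active at time $b$ lies in some block $j\ge i$, and that $q_{\alpha_j}$ holds.

*Clause (K2).* Suppose $\Box(D\vee\Box q_\alpha\to\sigma)$. Then $D$ is sufficient. Work in $T+H$, with $j$ as just described. If $j=i$, then (5) gives $\Box q_\alpha$, and hence $\sigma$. If $j>i$, the closing task of block $i$ has finished, and (6) gives $\sigma$. Thus $\Box(H\to\sigma)$.

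*Clause (K3).* Let $(\alpha,B,\beta)$ be a gate, and suppose $\Box(B\vee\Box\neg q_\beta\to\sigma)$. Again work in $T+H$. If $\alpha_j\ne\beta$, then (5) gives $\Box\neg q_\beta$, and hence $\sigma$.

If $\alpha_j=\beta$, then $j>i$. In each case there is a late task with a sufficient sentence before block $j$:

- For (g1), take the closing task of block $i$.
- For (g2), some letter between positions $i$ and $j$ differs from $\alpha$ and $\beta$. Otherwise $\beta$ would somewhere follow $\alpha$ immediately. Take the letter task at that position.
- For (g3), position $j$ is a test of $c$. So $i=\mu(j')$ for some $j'<j$. Take the pointer task of block $j'$.

This task has finished, so (6) gives $\sigma$. Thus $\Box(H\to\sigma)$.

*Clause (K4).* Let $\alpha$ have kind $(+,c,\varepsilon)$, and suppose $\Box(r_{c,\varepsilon}\to\sigma)$. Work in $T+r_{c,\varepsilon+1}$. The process is stuck at a pointer task $(r_{c,\varepsilon+1},t)$ in some block $k$. So $\nabla_t\,r_{c,\varepsilon+1}$ fails. By Lemma 1, $\nabla_z\,r_{c,\varepsilon+1}$ holds. Hence $t>z$.

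Since $t$ is the finishing time of block $\mu(k)$, we have $\mu(k)\ge i$. The two positions have different indices $\varepsilon$, so $\mu(k)>i$. Therefore $i=\mu(k')$ for some $k'<k$. The pointer task of block $k'$ is late, has sentence $r_{c,\varepsilon}$, and has finished. By (6), $\sigma$ holds. Thus $\Box(r_{c,\varepsilon+1}\to\sigma)$. ∎

### Conclusion of the proof

We have shown $\mathrm{PA}\vdash K$, so $\mathrm{PA}\vdash\Box K$. For the other conjuncts of $G_\pi$, reason in $\mathrm{PA}+C+\pi$.

If the process started, $\Sigma_1$-completeness and Lemma 7 would give $\Box\neg S$, contradicting $C$. So it never starts. Since $P$ never halts, there is no proof of $p_{\mathsf{end}}\to\bot$. Thus $\Diamond p_{\mathsf{end}}$. Moreover, for every $z$, the theory $T$ proves that the starting time $n$, if it exists, exceeds $z$.

Let $z\ge1$ be a proof of $u_\varepsilon\to\sigma$. Work in $T+u_{\varepsilon+1}$. The process is stuck at a task $(u_{\varepsilon+1},j)$, and Lemma 1 gives $j>z$. The task $(u_\varepsilon,j-1)$ in the preceding block has finished, so $\sigma$ holds. This proves $u_{\varepsilon+1}\rhd u_\varepsilon$.

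Finally, let $z$ be a proof of $u_1\to\sigma$. In $T+p_{\mathsf{end}}$, the process has reached the last block. So the task $(u_1,2n)$ has finished. Since $2n>z$, the sentence $\sigma$ holds. This proves $p_{\mathsf{end}}\rhd u_1$ and completes the proof of Theorem B. ∎

## 7. Proof of Theorem A

We first pass from $\Pi_1$ sentences to $\Pi_2$ sentences. Put

$$A:=C\wedge\Box\neg C.$$

By Löb's theorem, PA proves $\Diamond A\leftrightarrow\Diamond C$. Since $C$ is true and $T$ is sound, $\Diamond A$ is true.

**Lemma 9.** *From a $\Pi_2$ sentence $\psi$ one can compute a $\Pi_1$ sentence $\pi$ such that*

$$\mathrm{PA}+\Diamond A\vdash\psi\leftrightarrow\bigl(A\rhd(A\wedge\pi)\bigr).$$

*Proof.* Write $\psi$ as $\forall x\,\psi_x$, with $\psi_x$ in $\Sigma_1$. Let $\lambda$ be the $\Sigma_1$ sentence $\Box\neg C$. Let $\sigma_x$ be the form of $\psi_x\vee\lambda$ whose witnesses are exactly the witnesses of either disjunct. Put $\rho_x=\rho(\sigma_x,A)$.

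Let $R(x,b)$ say that some $y\le b$ witnesses $\sigma_x$ while $A\to\rho_x$ has no proof $\le y$. This relation is primitive recursive. If $b$ witnesses $\lambda$, then the least witness of $\sigma_x$ is at most $b$. In that case $R(x,b)$ is equivalent to $\rho_x$.

By diagonalization, choose $\pi$ such that, provably,

$$\pi\leftrightarrow\forall b\,\Bigl(b\text{ witnesses }\lambda\to\exists z\le b\,\bigl(\forall x<z\,R(x,b)\wedge\neg\nabla_z(A\wedge\pi)\bigr)\Bigr).$$

By collection, $\pi$ can be taken to be $\Pi_1$. Write $Y$ for $A\wedge\pi$.

Reason in $\mathrm{PA}+\Diamond A$. Then $\lambda$ is false. By Lemma 2(i), for all $x$,

$$\psi_x\iff\rho_x\iff\Box(A\to\rho_x).\tag{7}$$

Suppose $A\rhd Y$, and fix $x$. Work in $T+Y$. Take a witness $b$ of $\lambda$ and a number $z$ supplied by $\pi$. By Lemma 1, $\nabla_xY$ holds, so $z>x$. Hence $R(x,b)$ holds, and so does $\rho_x$. We have shown $\Box(Y\to\rho_x)$. Conservativity and (7) give $\psi_x$. Thus $\psi$ holds.

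Conversely, suppose $\psi$, and fix $z$. By (7), collection and $\Sigma_1$-completeness, $T$ proves that all $\rho_x$ with $x<z$ are true. It also proves that every witness of $\lambda$ exceeds $z$. So $T$ proves $A\wedge\neg\nabla_zY\to Y$. By Lemma 1, it proves $A\to\nabla_zY$. Since $z$ was arbitrary, $A\rhd Y$. ∎

For $\psi$ and $\pi$ as in Lemma 9, define the modal formula

$$J_\psi:=\Diamond A\wedge\bigl(A\rhd(A\wedge G_\pi)\bigr).$$

By Theorem B(a), $A\wedge G_\pi^*$ provably implies $A\wedge\pi$ for every realization $*$. Since $A$ implies $C$, Theorem B(b) makes the two sentences provably equivalent for the realization $\circ$. Lemma 9 therefore gives

$$\mathrm{PA}\vdash J_\psi^*\to\psi\quad\text{for every }*,\tag{8}$$

$$\mathrm{PA}\vdash\Diamond A\wedge\psi\to J_\psi^\circ.\tag{9}$$

**Proof of Theorem A.** A formula belongs to $L(T)$ if, for every assignment of sentences to its finitely many variables, the resulting sentence has a proof. So $L(T)$ is $\Pi^0_2$.

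Let $W_e$ be the $e$th r.e. set. We reduce the $\Pi^0_2$-complete set $\{e:W_e\text{ is infinite}\}$ to $L(T)$. Let $\psi_e$ be the $\Pi_2$ sentence

$$\forall\sigma\,\bigl(|W_e|>\ulcorner\sigma\urcorner\wedge\Box\sigma\to\sigma\text{ is true}\bigr).$$

With a new variable $v$, put

$$\chi_e:=J_{\psi_e}\to(\Box\Box v\to\Box v).$$

The map $e\mapsto\chi_e$ is computable.

Suppose $W_e$ is infinite. For every $\Sigma_1$ sentence $\sigma$, PA proves $|W_e|>\ulcorner\sigma\urcorner$. Hence $\mathrm{PA}+\psi_e\vdash\Box\sigma\to\sigma$. Taking $\sigma=\Box v^*$ and using (8), we get $\mathrm{PA}\vdash\chi_e^*$ for every $*$. So $\chi_e\in L(T)$.

Suppose instead that $W_e$ has exactly $k$ elements. Let $\zeta$ be the conjunction of $\Diamond A$, the statement $|W_e|\le k$, and the sentences $\neg\Box\sigma$ for the false $\Sigma_1$ sentences $\sigma$ with code below $k$. Since $T$ is sound, $\zeta$ is a true $\Pi_1$ sentence.

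PA proves every true $\Sigma_1$ sentence, so $\mathrm{PA}+\zeta\vdash\psi_e$. By (9), $\mathrm{PA}+\zeta\vdash J_{\psi_e}^\circ$.

Extend $\circ$ by $v^\circ=\neg\zeta$. If $T\vdash\chi_e^\circ$, then

$$T+\zeta\vdash\Diamond\zeta\to\Diamond\Diamond\zeta.$$

Since $\zeta$ is $\Pi_1$, PA proves $\Diamond\zeta\to\zeta$. Hence $T+\Diamond\zeta$ proves its own consistency. But this theory is sound, because $T+\zeta$ is consistent. This contradicts Gödel's second incompleteness theorem. So $\chi_e\notin L(T)$. ∎

## 8. Two further consequences

Solovay's second theorem reduces the always true formulas of provability logic to the always provable ones. No such reduction exists for $\Sigma_1$-conservativity.

**Corollary 10.** *The set of modal formulas true under all realizations is $\Sigma^0_2$-hard. It is therefore neither recursively enumerable nor many-one reducible to $L(T)$.*

*Proof.* Let $\psi$ be $\Pi_2$. By (8), (9) and the truth of $\Diamond A$, the formula $\neg J_\psi$ is true under all realizations exactly when $\psi$ is false. ∎

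The logics of provability and of $\Pi_1$-conservativity are the same for all sound r.e. extensions of PA. This also fails for $\Sigma_1$-conservativity.

**Corollary 11.** *There is a true $\Pi_1$ sentence $\pi$ such that $L(\mathrm{PA})\not\subseteq L(T)$ for every sound r.e. extension $T$ of $\mathrm{PA}+\pi$.*

*Proof.* Let $\pi$ be the reading of $\Diamond C$ over PA. By Theorem B(a) for PA, the modal formula $G_\pi\to\Diamond C$ belongs to $L(\mathrm{PA})$.

Suppose it belongs to $L(T)$, where $T\vdash\pi$, and now read the modalities over $T$. Theorem B(b) gives $T+C\vdash\Diamond C$. Since $T+C$ is sound, this contradicts the second incompleteness theorem. ∎
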